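\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\hbar}
\newcommand{\e}{\varepsilon}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\Lh}{\widehat{L}}
\newcommand{\Wt}{\widetilde{W}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\sS}{\mathsf{S}}
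\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Microlocal Tunnelling for Polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain the asymptotics of the tunnel effect between two components of a regular energy curve for $P=p^w(x,\h D_x)$, where $p$ is an elliptic polynomial of any degree whose leading form has simple roots. The number and the position of the components are arbitrary. When $p$ is even, the two eigenvalues of a Bohr-Sommerfeld doublet differ by
\[
\frac{2\h}{T}\left(\frac{\sum_{\beta}c_\beta\, e^{iS_\beta/\h}}{\prod_{j}(1+e^{iA_j/\h})^K}+\O(\h e^{-\sS/\h})\right).
\]
The sum is finite and nonempty, the $c_\beta$ are nonzero constants, and the $S_\beta$ are actions of complex paths joining the two components, all of imaginary part $\sS$. The $A_j$ are the actions of the other components, which are assumed not to be resonant. Without symmetry, a similar formula gives the width of the avoided crossings. The proof takes place in the Bargmann space and uses no Stokes graph. It rests on the periodicity of the splitting as a function of the quantum periods.
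\end{abstract}

\maketitle

\section{Introduction}

The splitting of the levels of a symmetric double well is the basic example of the tunnel effect. For $-\h^2\partial_x^2+V(x)$, the two eigenvalues of an excited doublet of energy $E$ differ by
\begin{equation}\label{eq:LL}
\frac{2\h}{T}\,e^{-\sS/\h}\bigl(1+\O(\h)\bigr),\qquad \sS=\int_{\rm barrier}\sqrt{V-E}\,dx,
\end{equation}
where $T$ is the classical period. The Schr\"odinger case is well understood, both through Agmon estimates \cite{HS84,Si} and through the complex WKB method \cite{Vo,GG,DDP}.

Much less is known for a general symbol $p(x,\xi)$. The Bohr-Sommerfeld rules describe the spectrum modulo $\O(\h^\infty)$, one component of the energy curve at a time \cite{HR,VN}. For analytic symbols and one component, Duraffour \cite{Du} reduced the error to $\O(e^{-c/\h})$ for some small $c>0$, with microlocal tunnelling as his motivation. The general estimates of tunnelling are likewise upper bounds \cite{MS}. The sharp results known to us need a special structure: a symbol $a(\xi)+V(x)$ \cite{HS88,HP}, a symbol $a(\xi)+\h b(x,\xi)$ \cite{DR}, or an energy close to a saddle \cite{CP}. For two arbitrary components there is no forbidden region in $x$, and no Agmon distance.

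The expected answer goes back to Wilkinson \cite{Wi} and Creagh \cite{Cr}: the splitting should be a sum over complex classical paths. Le Deunff, Mouchet and Schlagheck \cite{LM,LMS} derived such sums formally, including the resonant denominators produced by further components. Harada, Mouchet and Shudo \cite{HMS} studied them for polynomial Hamiltonians, and pointed out that the Stokes phenomenon is treated only heuristically. Indeed, the eigenvalue equation has order greater than two, so that crossing Stokes lines generate new ones \cite{BNR,GMN}.

In this article we prove a formula of this type for all elliptic polynomials whose leading form has simple roots. We also prove that the sum is never empty. To our knowledge, neither the existence of the tunnelling exponent nor an exponential lower bound was known in this generality. The proof does not tell which paths contribute, and it does not compute their coefficients. It also does not cover the general analytic symbols of \cite{Du}.

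The idea that spectral quantities should be Laurent series in exponentiated periods comes from exact WKB analysis \cite{Vo,GMN}. The closest rigorous result we know in arbitrary order is that of Simpson \cite{Sim}, who showed that the growth rates of the monodromy of a generic connection are periods. It gives neither asymptotics nor information on splittings. We use no result from these works.

\subsection{Mathematical Formulation of the Problem}

\subsubsection{Assumptions on the symbol}
Let $p$ be a real polynomial of degree $m$ on $\R^2$, with leading form $p_m$. Let $P=p^w(x,\h D_x)$, let $I$ be a compact interval, and put $\Sigma_E=\{p=E\}\subset\C^2$.
\begin{enumerate}[label=\textit{H.\arabic*}]
\item\label{H1} \textit{Ellipticity}: $p_m>0$ on $\R^2\setminus\{0\}$, and $p_m$ is a product of pairwise non-proportional complex linear forms.
\item\label{H2} \textit{Regularity}: $I$ contains none of the finitely many critical values of $p:\C^2\to\C$.
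\item\label{H3} \textit{Several wells}: for $E\in I$, the real curve $\Sigma_E\cap\R^2$ consists of $N\geq2$ ovals $\gamma_1,\dots,\gamma_N$.
\end{enumerate}
The condition on the roots holds for a generic elliptic leading form. The ovals may be nested, as for $(x^2+\xi^2-1)^2+\frac1{10}x^4$. We orient them by the Hamiltonian flow, and we consider two situations.
\begin{itemize}
\item[(S)] \textit{Symmetric case}: $p(-X)=p(X)$ and $\gamma_2=-\gamma_1$. We put $\Gamma=\{\pm1\}$.
\item[(A)] \textit{Avoided crossings}: $\gamma_1,\gamma_2$ are any two ovals. We put $\Gamma=\{1\}$.
\end{itemize}
The lattice $\HH=H_1(\Sigma_E/\Gamma,\Z)$ is locally constant in $E$. We denote by $\HH_0$ the sublattice generated by $\gamma_1$ and $\gamma_2$. In case (S) a class is \emph{odd} if it is represented by a path in $\Sigma_E$ from a point $X\in\gamma_1$ to $-X\in\gamma_2$. We set
\[
S_\beta=\int_\beta\xi\,dx,\qquad A_j=S_{\gamma_j},\qquad T_j=\partial_EA_j>0,\qquad \mathsf D=\prod_{j\geq3}\bigl(1+e^{iA_j/\h}\bigr).
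\]
When $N=2$ we have $\mathsf D=1$. The oval $\gamma_j$ is \emph{quantized} if $A_j\in2\pi\h(\Z+\frac12)$.

\subsubsection{Statement of the Main Theorem}

\begin{definition}[Tunnelling Sum]
A tunnelling sum of exponent $\sS$ on an interval $J\subset I$ is an expression
\[
\Theta=\mathsf D^{-K}\sum_{\beta\in\mathcal B}c_\beta\,e^{iS_\beta/\h}.
\]
Here $K\geq 0$ is an integer, and $\mathcal B\subset\HH$ is a finite \emph{nonempty} set of classes that are distinct modulo $\HH_0$. The $c_\beta$ are \emph{nonzero} constants, independent of $E$ and $\h$. Finally $\Im S_\beta(E)=\sS(E)>0$ for all $\beta\in\mathcal B$ and $E\in J$.
\end{definition}

\begin{theorem}\label{th}
Assume \ref{H1}--\ref{H3}. There is a finite set $F\subset I$ such that every compact interval $J\subset I\setminus F$ carries a tunnelling sum $\Theta$ with the following property. For each $\delta>0$, the statement below holds uniformly as $\h\to0$.

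\textup{Case (S).} All the classes of $\mathcal B$ are odd. Let $E\in J$ be such that $\gamma_1$ is quantized and $|\mathsf D|\geq\delta$. Then $P$ has exactly two eigenvalues within $\h^{5/4}$ of $E$, namely $E_+$ with an even and $E_-$ with an odd eigenfunction, and
\begin{equation}\label{eq:S}
E_--E_+=\frac{2\h}{T_1}\Bigl(\Theta+\O\bigl(\h e^{-\sS(E)/\h}\bigr)\Bigr).
\end{equation}

\textup{Case (A).} Let $b$ be a real polynomial of degree at most $m-2$ whose time averages over $\gamma_1$ and $\gamma_2$ differ at every energy of $J$. Let $E\in J$ and $|\mu_0|\leq\h/\delta$, and evaluate the actions $A_j,S_\beta$ on the curve $\{p+\mu_0b=E\}$. Suppose that $\gamma_1$ and $\gamma_2$ are quantized and that $|\mathsf D|\geq\delta$. Then for $|\mu-\mu_0|\leq\h^{3/2}$ the operator $P+\mu b^w$ has exactly two eigenvalues $E_1(\mu),E_2(\mu)$ within $\h^{5/4}$ of $E$, and
\begin{equation}\label{eq:A}
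\min_\mu\,\bigl(E_2(\mu)-E_1(\mu)\bigr)^2=\frac{4\h^2}{T_1T_2}\Bigl(\Theta+\O\bigl(\h e^{-\sS(E)/\h}\bigr)\Bigr).
\end{equation}
\end{theorem}

Such a polynomial $b$ exists near every energy, by Lemma \ref{lem:top}. Each term of $\Theta$ exceeds the remainder by a factor $1/\h$. The terms can still interfere, as in the models of \cite{GM}, but generically they rarely cancel.

\begin{corollary}\label{cor}
Let $E_*\notin F$ be an interior point of $I$ at which $\beta\mapsto S_\beta(E_*)$ is injective on $\HH$. For almost every $p$ (almost every even $p$ in case \textup{(S)}), this holds at all but countably many energies. Let $g(\h)$ be the splitting of the doublet, or the minimal gap of the crossing, defined by $A_j=2\pi\h(\lfloor A_j(E_*)/2\pi\h\rfloor+\frac12)$ for $j=1,2$. Put $\sS_*=\sS(E_*)$ in case \textup{(S)} and $\sS_*=\sS(E_*)/2$ in case \textup{(A)}. For every $\epsilon>0$ there is $C$ such that
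\[
C^{-1}\h\,e^{-\sS_*/\h}\leq g(\h)\leq C\h\,e^{-\sS_*/\h}
\]
for all $1/\h$ outside a set of upper density at most $\epsilon$.
\end{corollary}

\subsection{Scheme of the Proof}
In the Bargmann space, $P-E$ is an ordinary differential operator of order $m$. We place it in a family of holomorphic perturbations on a large disc of radius $R$ (Section \ref{sec:B}). Modulo gauge transformations and errors $e^{-cR^2/\h}$, this family is parametrized by its quantum periods. A further gauge transformation shifts these periods by any multiple of $2\pi i$ (Section \ref{sec:G}). Hence the splitting is a nearly periodic holomorphic function $W$ of the periods, on a domain of size $1/\h$. A perturbation argument shows that $|W|$ reaches $R^{-C/\h}$, which is far above the errors (Section \ref{sec:W}). Such a function is close to a Laurent polynomial in the exponentiated periods, once its poles are removed. A small change of $\h$ is itself one of our perturbations, and this forces the coefficients to converge (Section \ref{sec:C}).

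\section{Bargmann Transform and truncated operators}\label{sec:B}
\textit{In this section we define the spectral problem for perturbations given on a disc only, and we show that gauge transformations preserve it.}

\subsection{The Bargmann Transform}
Put $z=(x-i\xi)/\sqrt2$ and $\zeta=(x+i\xi)/\sqrt2$. The real phase space is $\{\zeta=\bar z\}$, and $\zeta dz-i\xi dx$ is the differential of an even polynomial. With $\Phi_0=|z|^2/2$, the Bargmann transform \cite{Fo} identifies $L^2(\R)$ with the space of entire functions normed by
\[
\|u\|^2=\frac1{\pi\h}\int_\C|u|^2e^{-2\Phi_0/\h}\,dL(z).
\]
It preserves parity, and it turns $z^w,\zeta^w$ into $z,\h\partial$. The functions $e_j=z^j/\sqrt{j!\h^j}$ form an orthonormal basis, and $|u|\leq\|u\|e^{\Phi_0/\h}$. For a polynomial $f$, the number $\langle f^wu,u\rangle$ is given by the integral above with an additional factor $f+\O(\h\langle z\rangle^{\deg f-2})$, the anti-Wick symbol.

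After a dilation $(x,\xi)\mapsto(\lambda x,\xi/\lambda)$, we may assume that the coefficient $a$ of $\zeta^m$ in $p$ is nonzero. Let $\EE_r$ be the Banach space of the symbols
\[
q=\sum_{k<m}q_k(z)\zeta^k=\sum_{k<m}\sum_{l\geq0}q_{kl}z^l\zeta^k,\qquad\|q\|_r=\sum|q_{kl}|r^{k+l}<\infty,
\]
and put $\Op(q)=\sum q_k(z)(\h\partial)^k$. We fix $E_0\in I$, write $\Sigma=\Sigma_{E_0}$, and consider
\[
L_q=P-E_0+\Op(q),\qquad q\in\QQ=\{q\in\EE_{2R}:\|q\|_{2R}<\eta\}.
\]
This operator has order $m$ and leading term $a(\h\partial)^m$. In case (S), the elements of $\QQ$ are required to be even.

We choose first $R$ large, then $\eta\leq 1$ small, and finally $\h$ small. The constants $c,C>0$ are independent of $R$ and $\eta$, and may change from line to line. The constants implied by $\O$ may depend on $R$ and $\eta$. We use two sizes of remainders,
\[
\e=e^{-c/\h},\qquad\theta=e^{-cR^2/\h}.
\]

\subsection{Truncation}
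Let $\Pi$ be the orthogonal projection on the polynomials of degree less than $n=\lfloor R^2/64\h\rfloor$. It is the Taylor truncation, so $\Lh_q=\Pi L_q\Pi$ is a well defined matrix. In case (S) it splits by parity as $\Lh_q^+\oplus\Lh_q^-$. For $0\leq\alpha\leq\frac12$, put $\Lambda_ke_j=e^{\alpha\min(j,k)}e_j$. The truncations of $z$ and $\h\partial$ are weighted shifts of norm at most $R/8$. Hence
\begin{equation}\label{eq:opnorm}
\|\Lambda_k\Pi\,\Op(q)\Pi\Lambda_k^{-1}\|\leq\|q\|_{R/4},
\end{equation}
and this remains true with $n+1$ in place of $n$. We call $P'=P+b^w$ a \emph{real perturbation} if $b$ is a real $\Gamma$-invariant polynomial of degree at most $m-2$ with coefficients $\O(\h)$.

\begin{lemma}[Decay]\label{lem:decay}
There is $\alpha>0$, independent of $R$, such that for all $q\in\QQ$, $k\geq0$ and $u=\Pi u$,
\[
\|\Lambda_ku\|\leq\|\Lambda_k\Lh_qu\|+e^{C/\h}\|u\|.
\]
The eigenfunctions of a real perturbation with eigenvalue near $E_0$ satisfy $\|\Lambda_\infty u\|\leq e^{C/\h}\|u\|$.
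\end{lemma}
\begin{proof}
This is a Combes--Thomas argument. The anti-Wick symbol of $P$ is at least $c|z|^m-C$, so $\langle Pv,v\rangle\geq\sum(c(\h j)^{m/2}-C)|v_j|^2$. The matrix of $P$ has at most $2m+1$ nonzero diagonals, with entries bounded by $C(1+\h j)^{m/2}$. For small $\alpha$, a lower bound of the same form therefore holds for the real part of $\Lambda_kP\Lambda_k^{-1}$. By \eqref{eq:opnorm}, it holds for the real part of $\Lambda_k\Lh_q\Lambda_k^{-1}$ as well. The coefficient of $|v_j|^2$ exceeds $1$ for $j\geq C/\h$. We conclude by taking $v=\Lambda_ku$. The same argument applies to $P'$.
\end{proof}

In particular, the eigenvectors of $P'$ and of $\Pi P'\Pi$ near $E_0$ give $\O(\theta)$-quasimodes of each other. The two spectra thus agree there modulo $\O(\theta)$, with multiplicities and parities.

\subsection{Equivalent operators}
For $Y=(u,\h\partial u,\dots,(\h\partial)^{m-1}u)$, the equation $L_qu=0$ reads $\h\partial Y=\mathsf A_qY$, where $\mathsf A_q(z)$ is a companion matrix.

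\begin{definition}[Equivalence]
We write $q\sim q'$ if there is a holomorphic matrix $\mathsf F$ on $\{|z|<R/2\}$ such that
\[
\mathsf F^{\pm1}=\O(1),\qquad \h\partial\mathsf F+\mathsf F\mathsf A_q-\mathsf A_{q'}\mathsf F=\O(\theta).
\]
In case (S), we require that $\mathsf F$ either preserve or reverse parity. The equivalence is called even or odd accordingly.
\end{definition}

A second way of comparing operators is to change $\h$. Let $0\leq1/\h'-1/\h\leq1$, and let $L_{q'}$ be defined with the parameter $\h'$. Then
\begin{equation}\label{eq:change}
(\h/\h')^mL_{q'}=L_q,\qquad q=q'+\O(\h),
\end{equation}
where $L_q$ is defined with the parameter $\h$. We say that $q$ is \emph{almost singular} if $\Lh_qu=\O(\theta)$ for some unit vector $u$.

\begin{lemma}\label{lem:transfer}
Almost singularity is preserved by an equivalence, and by the passage from $(\h',q')$ to $(\h,q)$ in \eqref{eq:change}. In case \textup{(S)}, the parity of $u$ is reversed by odd equivalences and preserved otherwise.
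\end{lemma}
\begin{proof}
Let $q\sim q'$ and $\Lh_qu=\O(\theta)$, with $\|u\|=1$. Lemma \ref{lem:decay} gives $e^{-\alpha n}\|\Lambda_nu\|=\O(\theta)$. The vector $Y$ built from $u$ satisfies $\Pi(\h\partial-\mathsf A_q)Y=\O(\theta)$. Put $\widetilde Y=\Pi\mathsf FY$. We have $\Pi f=\Pi f\Pi$ for every holomorphic function $f$, so $\|\widetilde Y\|\asymp1$ by \eqref{eq:opnorm}, and
\[
\Pi(\h\partial-\mathsf A_{q'})\widetilde Y=\Pi\mathsf F(\h\partial-\mathsf A_q)Y+\O(\theta)-\Pi\,\h\partial\,(1-\Pi)\mathsf FY.
\]
The last term involves only the component of $\mathsf FY$ on $e_n$. This component is $\O(e^{-\alpha n}\|\Lambda_nu\|)$ by \eqref{eq:opnorm}. The right side is thus $\O(\theta)$. Hence the first entry $\tilde u$ of $\widetilde Y$ satisfies $\|\tilde u\|\asymp1$ and $\Lh_{q'}\tilde u=\O(\theta)$.

In \eqref{eq:change}, the two values of $n$ differ by $\O(1)$, and the two norms are uniformly equivalent in degree $n+\O(1)$ or less. It suffices to drop the last $\O(1)$ components of $u$, which are $\O(\theta)$.
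\end{proof}

\section{Analysis of the geometry}\label{sec:G}
\textit{In this section we show that an operator is determined, up to equivalence, by its quantum periods modulo $2\pi i$.}

\subsection{Topology of the energy curve}
By \ref{H1} and \ref{H2}, $\Sigma$ is a smooth projective curve of degree $m$ with $m$ points removed. It is therefore connected, and its first Betti number is $(m-1)^2$. The time form $\varpi=dx/\partial_\xi p=dz/(i\partial_\zeta p)$ is holomorphic on $\Sigma$, nowhere zero and $\Gamma$-invariant. Under the perturbation $p+\mu b$ we have $\partial_\mu S_\beta=-\int_\beta b\varpi$.

\begin{lemma}\label{lem:top}
\textup{(i)} The distinct images of the ovals in $\Sigma/\Gamma$ form part of a basis of $\HH$.

\textup{(ii)} If $\beta\in\HH\otimes\R$ is nonzero, then $\int_\beta b\varpi\neq0$ for some real $\Gamma$-invariant polynomial $b$ of degree at most $m-2$.
\end{lemma}
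\begin{proof}
(i) These images are disjoint simple closed curves. No component of their complement is relatively compact. Otherwise the harmonic functions $\Im x$ and $\Im\xi$ would vanish on its preimage, by the maximum principle. Hence each curve is crossed exactly once by a proper arc that misses the others. These arcs provide dual integral classes.

(ii) The forms $b\varpi$ with $\deg b\leq m-2$ are the holomorphic forms on $\Sigma$ with at most simple poles at infinity. Together with their complex conjugates they span $H^1(\Sigma,\C)$. We conclude by averaging over $\Gamma$ and taking the real and imaginary parts of $b$.
\end{proof}

Consequently, a real perturbation can shift the actions of the ovals by any amounts $\O(\h)$ that are compatible with $\Gamma$.

\subsection{A division lemma}
For a symbol $g$, we define $\nabla_qg$, of degree less than $m$ in $\zeta$, by Euclidean division:
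\[
L_q\Op(g)=G'L_q+\h\,\Op(\nabla_qg).
\]
At $\h=0$, it is the Poisson bracket of the symbol of $L_q$ with $g$, reduced modulo that symbol. Let $\nabla_*g$ be the remainder of $\partial_\zeta p_m\,\partial_zg-\partial_zp_m\,\partial_\zeta g$ modulo $p_m=a\prod(\zeta-\lambda_jz)$. If $g$ is homogeneous of degree $l$, then $\nabla_*g$ is homogeneous of degree $l+m-2$, and
\[
(\nabla_*g)(1,\lambda_j)=l\,\partial_\zeta p_m(1,\lambda_j)\,g(1,\lambda_j).
\]
The $\lambda_j$ are distinct. Hence $\nabla_*$ is injective in each degree $l\geq1$, and bijective with inverse of norm at most $C/l$ for $l\geq m-1$. Let $\VV$ be a graded complement of its range. It contains the polynomials of degree at most $m-2$, and its dimension is $\frac12m(m-1)+\frac12(m-1)(m-2)=(m-1)^2$.

By induction on the degree, every polynomial is equal on $\Sigma$ to $v+\{p,g\}$ with $v\in\VV$, and $\{p,g\}\varpi$ is exact. Polynomial forms span $H^1(\Sigma,\C)$. Comparing dimensions, we find that
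\begin{equation}\label{eq:iso}
\VV\ni v\longmapsto[v\varpi]\in H^1(\Sigma/\Gamma,\C)\quad\text{is an isomorphism.}
\end{equation}
Here and below, in case (S), we keep only the even part of $\VV$. This decomposition is classical in the theory of Abelian integrals \cite{Ga}. We need the following quantum version, whose accuracy improves with $R$.

\begin{lemma}[Division]\label{lem:div}
For $q\in\QQ$, every $\Gamma$-invariant $w\in\EE_{2R}$ can be written as $w=v+\nabla_qg+r$, with $v\in\VV$ and
\[
\|v\|_R+\|g\|_R=\O(\|w\|_{2R}),\qquad\|r\|_{R/2}=\O(\theta\|w\|_{2R}).
\]
The terms are $\Gamma$-invariant, linear in $w$ and holomorphic in $q$.
\end{lemma}
\begin{proof}
We replace $(z,\zeta)$ by $(Rz,R\zeta)$ and divide $L_q$ by $R^m$. The semiclassical parameter becomes $h=\h/R^2$, and the symbol differs from $p_m$ by at most $C/R$ in $\EE_2$. In the composition and in the division, each derivative in $z$ carries a factor $h$. Therefore $\nabla_q-\nabla_*=\sum_{j=0}^m\mathsf C_j\partial_z^j$, where the matrices $\mathsf C_j(z)$ act on $(g_0,\dots,g_{m-1})$. Their norms at radius $1$ are at most $C(R^{-1}+h)$ for $j\leq1$, and at most $Ch^{j-1}$ for $j\geq2$.

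Write any $w'\in\EE_1$ as $v(w')+\nabla_*\mathsf Tw'$, with $\mathsf T$ graded. We have $\|\mathsf Tw'\|_1+\|\partial_z\mathsf Tw'\|_1\leq C\|w'\|_1$. Let $\pi_l$ be the truncation at total degree $l=\lfloor c/h\rfloor$. In degree at most $l$, the norm of $h\partial_z$ is at most $c$. Thus, for $c$ small and $R$ large,
\[
\|(\nabla_q-\nabla_*)\pi_l\mathsf T\|_{\EE_1\to\EE_1}\leq C(R^{-1}+h+c)\leq\tfrac12.
\]
We solve $w'+(\nabla_q-\nabla_*)\pi_l\mathsf Tw'=w$ by a Neumann series, and put $g=\pi_l\mathsf Tw'$. Then $w=v(w')+\nabla_qg+(1-\pi_{l+m-2})w'$. The norm of the last term at radius $\frac12$ is at most $2^{-l}\|w'\|_1$, and $2^{-l}=\O(\theta)$.
\end{proof}

\subsection{Quantum periods}
We choose a basis of $\HH$ that begins with the images of the ovals, and representatives that avoid $\{\partial_\zeta p=0\}$. The ovals avoid this set, since $\partial_zp=\overline{\partial_\zeta p}$ on them. Let $\Omega\Subset\Sigma\cap\{\partial_\zeta p\neq0\}$ be a $\Gamma$-invariant neighbourhood of the preimages of these curves. We use $z$ as a local coordinate on $\Omega$, and we shrink $\Omega$ slightly when necessary.

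The full symbol $\ell=\sum_{k\leq m}\ell_k(z)\zeta^k$ of $L_q$ has a simple root $\sigma_0$ close to $\zeta$ on $\Omega$. We consider the Riccati expression
\[
\mathcal R(\sigma)=e^{-\frac1\h\int\sigma dz}L_q\,e^{\frac1\h\int\sigma dz}=\sum\ell_k(\h\partial+\sigma)^k1.
\]
The next lemma is a form of the analytic WKB construction of \cite{Sj}, which is also the starting point of \cite{Du}.

\begin{lemma}\label{lem:ric}
There is $\sigma_q=\sigma_0+\O(\h)$, holomorphic on $\QQ\times\Omega$, with $\mathcal R(\sigma_q)=\O(\e)$. Any holomorphic $\sigma=\sigma_0+\O(\h)$ satisfies $\sigma-\sigma_q=\O(\sup|\mathcal R(\sigma)|+\e)$ on compact subsets of $\Omega$.
\end{lemma}
\begin{proof}
The difference $\mathcal R(\sigma)-\ell(z,\sigma)$ is a polynomial in the $(\h\partial)^k\sigma$, and each of its monomials contains a derivative. Put $\Psi(\sigma)=\sigma-\mathcal R(\sigma)/\partial_\zeta\ell(z,\sigma_0)$. If $\sigma$ and $\tilde\sigma$ are close to $\sigma_0$, the Cauchy estimates show that $|\Psi\sigma-\Psi\tilde\sigma|$ is at most half of the supremum of $|\sigma-\tilde\sigma|$ on the disc of radius $C\h$ around the given point. Moreover $\Psi\sigma_0-\sigma_0=\O(\h)$. Both assertions follow by iterating $c/\h$ times.
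\end{proof}

We define the \emph{quantum periods} $s_\beta(q)=\h^{-1}\int_\beta\sigma_q\,dz$ on the basis, and we extend them by linearity. This makes sense in case (S) because $\sigma_q$ is odd. For $P'-E$, where $P'$ is a real perturbation, the transport equation gives $\sigma_q=\zeta-\frac\h2\frac{d}{dz}\log\partial_\zeta p+\O(\h^2)$ on the corresponding energy curve. Hence
\begin{equation}\label{eq:per}
s_\beta=iS_\beta/\h+\iota_\beta+\O(\h),
\end{equation}
with constants $\iota_\beta\in\frac{i\pi}2\Z$. On an oval, $i\partial_\zeta p$ is the velocity $\dot z$, whose winding number is $\pm1$. So $\iota_{\gamma_j}=\pm i\pi$, which is Maslov's correction.

We write the periods of the basis as $s=(s^0,t)$, with $t\in\C^d$. Here $s^0=(s_{\gamma_1},s_{\gamma_2})$ in case (A) and $s^0=s_{\gamma_1}$ in case (S). For $j\geq3$, $s_{\gamma_j}$ is one of the coordinates $t_i$, or twice one of them. By \eqref{eq:iso}, the differential of $\h s$ along $\VV$ is uniformly invertible near $0$. Therefore \emph{$s$ is a system of coordinates on a fixed neighbourhood of $0$ in $\VV$, and its range contains a polydisc of radius $\asymp1/\h$.}

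\begin{lemma}\label{lem:pergauge}
Let $q\sim q'$, with $q'-q=\O(\h)$. Let $f_0$ be the first entry of the vector $\mathsf F\cdot((\h\partial+\sigma_q)^k1)_{k<m}$. Then $|f_0|\asymp1$ on $\Omega$, and
\[
s_\beta(q')=s_\beta(q)+\int_\beta d\log f_0+\O(\e).
\]
In \eqref{eq:change}, the periods of the two sides agree modulo $\O(\e)$.
\end{lemma}
\begin{proof}
This vector has size $\asymp1$, and it is annihilated by $\h\partial+\sigma_q-\mathsf A_{q'}$ modulo $\O(\e)$. Its entries are therefore $(\h\partial+\sigma_q)^kf_0+\O(\e)=\sigma_q^kf_0+\O(\h)$. It follows that $|f_0|\asymp1$, and that $\sigma_q+\h\partial f_0/f_0$ solves the Riccati equation of $q'$ modulo $\O(\e)$. We apply Lemma \ref{lem:ric}. For \eqref{eq:change}, we apply it to $(\h/\h')\sigma_{q'}$.
\end{proof}

\subsection{Periodicity}
A \emph{shift} is a homomorphism $\bn:\HH\to\Z$. In case (S) we also admit \emph{odd shifts}. These take values in $\frac12\Z$, and fail to be integers exactly on the odd classes.

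\begin{proposition}\label{prop:red}
Let $\bn$ be a fixed shift. Let $q$ satisfy $\|q\|_{2R}<\eta/2$ and lie at distance $\O(\h)$ from $\VV$. There is $v\in\VV$, depending holomorphically on $q$, such that
\[
q\sim v,\qquad v=q+\O(\h),\qquad s(v)=s(q)+2\pi i\bn+\O(\e).
\]
The equivalence is odd exactly when $\bn$ is odd.
\end{proposition}
\begin{proof}
\textit{1) The case $\bn=0$.} We use Moser's path method. Write $q=v_0+w$ by a fixed projection onto $\VV$, so that $w=\O(\h)$. For $0\leq\lambda\leq1$, put $q_\lambda=v_\lambda+(1-\lambda)w$. We define $v_\lambda$ by a differential equation in $\VV$: its derivative $\dot v_\lambda$ is the $\VV$-component of $w$ given by Lemma \ref{lem:div} at $q_\lambda$. Then $\dot q_\lambda=-\nabla_{q_\lambda}g_\lambda+\O(\theta)$, with $g_\lambda=\O(\h)$.

Let $\mathsf G_\lambda=\O(\h)$ be the matrix by which $\Op(g_\lambda)$ acts on the vectors $Y$ of the solutions of $L_{q_\lambda}$. Write $\mathsf A=\mathsf A_{q_\lambda}$. The matrix $\h\partial\mathsf G+[\mathsf G,\mathsf A]$ vanishes except for its last row, which consists of the coefficients of $a^{-1}\h\nabla_{q_\lambda}g_\lambda$. Hence
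\[
\dot{\mathsf A}=\partial\mathsf G+\h^{-1}[\mathsf G,\mathsf A]+\O(\theta).
\]
We solve $\dot{\mathsf F}=\h^{-1}\mathsf G\mathsf F$ with $\mathsf F_0=1$. Then $\mathsf F^{\pm1}=\O(1)$. The matrix $\mathsf R=\h\partial\mathsf F+\mathsf F\mathsf A_q-\mathsf A\mathsf F$ vanishes at $\lambda=0$ and satisfies $\dot{\mathsf R}=\h^{-1}\mathsf G\mathsf R+\O(\theta)$. So $q\sim v_1$. The integrals in Lemma \ref{lem:pergauge} vanish, by continuity in $\lambda$.

\textit{2) The general case.} By composition and by step 1, we may assume that $q\in\VV$ and that $\bn$ belongs to a fixed finite set of generators. By \eqref{eq:iso}, there is a holomorphic form on $\Sigma/\Gamma$ with periods $2\pi i\bn$. The exponential of its primitive is a nowhere vanishing holomorphic function $f$ on $\Sigma$. In case (S), it has the parity of $\bn$. Since $\Sigma$ is smooth, $f=\sum_{k<m}f_k(z)\zeta^k$ with entire $f_k$.

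If $\eta$ is small, $f$ has no zero on $\{\ell=0,\ |z|\leq4R\}$. The matrix $\mathsf F$ of $\Op(f)$ on the solutions of $L_q$ equals $f(z,\mathsf A_q)+\O(\h)$. It is therefore boundedly invertible for $|z|\leq4R$. The matrix $(\h\partial\mathsf F+\mathsf F\mathsf A_q)\mathsf F^{-1}=\mathsf A_q+\O(\h)$ is the companion matrix of the equation satisfied by the functions $\Op(f)u$, where $L_qu=0$. It is thus $\mathsf A_{q'}$ for some $q'=q+\O(\h)$. In Lemma \ref{lem:pergauge} we have $f_0=f+\O(\h)$, so the periods are shifted by $2\pi i\bn$. We finish by applying step 1 to $q'$.
\end{proof}

\section{Construction of the tunnelling amplitude}\label{sec:W}
\textit{In this section we extend the splitting to a holomorphic function of the periods. We prove that this function is invariant under equivalence, and that it is not too small.}

\subsection{Bohr-Sommerfeld rules for complex perturbations}
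We recall the smooth Bohr-Sommerfeld rule for several components \cite[Theorem 6.1]{VN}. The spectrum of a real perturbation near $E_0$, counted with multiplicity, is modulo $\O(\h^2)$ the disjoint union over $j$ of the energies at which $\gamma_j$ is quantized. Each of these energies carries a quasimode microlocalized on $\gamma_j$. In case (S), the sum and the difference of the quasimodes on $\gamma_1$ and $\gamma_2$ show that a doublet has one even and one odd eigenfunction. This gives the assertions of Theorem \ref{th} on the number of eigenvalues.

For complex perturbations we need only the following estimate. See \cite{Ro} for related results with one component.

\begin{proposition}\label{prop:BS}
There is $c_0>0$ such that the following holds for $q\in\QQ$. If $|1-e^{s_{\gamma_j}(q)}|\geq e^{-c_0/\h}$ for all $j$, then $\Lh_q$ is invertible and $\|\Lh_q^{-1}\|\leq e^{1/\h}$.
\end{proposition}
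\begin{proof}
Suppose that $u=\Pi u$, $\|u\|=1$ and $\|\Lh_qu\|\leq e^{-1/\h}$. Put $\rho=R/8$. On $|z|=\rho$ we have $L_qu=\O(e^{\rho^2/2\h})$. On $|z|\leq\rho/2$, the Cauchy estimates then give $(1-\Pi)L_qu=\O(e^{\rho^2/2\h}2^{-n})$. This is $\O(\theta)$, because $\log2>\frac12$. Hence $L_qu=\O(\e e^{\Phi_0/\h})$ on that disc.

By \eqref{eq:opnorm} and Lemma \ref{lem:decay}, we have $\|(P-E_0)u\|\leq2\eta$. The anti-Wick symbol of $(P-E_0)^2$ is at least $\frac12(p-E_0)^2-C\h$. So a quarter of the mass of $u$ lies in $\{|p-E_0|\leq4\eta\}$. There is thus a point $z_*$, within $C\eta$ of some oval $\gamma_j$, at which $|u|\geq c\h^{1/2}e^{\Phi_0/\h}$.

On a fixed annulus around $\gamma_j$ in the $z$-plane, we divide: $L_q=L'(\h\partial-\sigma_q)+\mathcal R(\sigma_q)$. The function $w=(\h\partial-\sigma_q)u$ satisfies $w=\O(e^{\Phi_0/\h})$ and $L'w=\O(\e e^{\Phi_0/\h})$. The symbol of $L'$ at $(z,\bar z)$ is close to $\partial_\zeta p$, so it does not vanish. Let $\Phi=\Phi_0-\chi$, where $\chi\geq0$ has compact support in the annulus, is positive on $\gamma_j$, and is small in $C^2$. We claim that $w=\O(e^{\Phi/\h})$.

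The claim is clear unless $|w|e^{-\Phi/\h}$ attains its maximum at a point $z_0$ of the support of $\chi$. In that case put $\zeta_0=2\partial\Phi(z_0)$. The function $w(z)e^{-\zeta_0(z-z_0)/\h}$ is $\O(|w(z_0)|)$ for $|z-z_0|\leq\h^{1/2}$. The Cauchy estimates give $(\h\partial)^kw(z_0)=(\zeta_0^k+\O(\h^{1/2}))w(z_0)$. Hence $|w(z_0)|\leq C|L'w(z_0)|=\O(e^{\Phi(z_0)/\h})$, which proves the claim.

We now integrate $(\h\partial-\sigma_q)u=w$ around a small translate of $\gamma_j$ through $z_*$. Along this loop, $\Re\int\sigma_qdz-\Phi_0$ varies by at most $C\eta$. We obtain
\[
|1-e^{-s_{\gamma_j}}|\,|u(z_*)|=\O\bigl(e^{(\Phi_0(z_*)-c+C\eta)/\h}\bigr).
\]
This contradicts the hypothesis if $\eta$ and $c_0$ are small.
\end{proof}

\subsection{The gap of a transversal family}
A value of the coordinate $t_i$ is \emph{resonant} if it makes some $e^{s_{\gamma_j}}$ with $j\geq3$ equal to $1$. We remove the discs of radius $2e^{-c_0/\h}$ around these values, and call them the \emph{holes}. We say that $t$ is \emph{non-resonant} if its coordinates stay at a fixed distance from the holes.

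For $E$ near $E_0$, we denote by $(s^0(E),t(E))$ the periods of $P-E$. Let $k$ be an integer vector with $2\pi ik-s^0(E)=\O(1)$. A \emph{transversal family} is a holomorphic map $y\mapsto\bq(y)\in\QQ$ on a fixed polydisc around $0$, with the following properties. Its values lie within $\O(\h)$ of a point of $\VV$, we have $s^0(\bq(y))=2\pi ik+y$, and $t(\bq(y))$ avoids the holes.

By Proposition \ref{prop:BS}, $\det\Lh_{\bq(y)}$ can vanish only if some $y_j$ is $\O(\e)$. Its winding number along a small loop around $\{y_j=0\}$ is $1$. In case (S), this holds for each of $\det\Lh^\pm$. Indeed, use $s$ and the component transverse to $\VV$ as coordinates. All such loops are homotopic within the region covered by Proposition \ref{prop:BS}. One of them is $P'-E'$, where $P'$ is a suitable real perturbation and $E'$ runs around a circle. For that loop we apply the smooth rule.

\begin{definition}[Gap]
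In case (S), $\det\Lh^\pm_{\bq(y)}$ has a single zero $y_\pm=\O(\e)$. We put $\gap(\bq)=y_--y_+$.

In case (A), $\det\Lh_{\bq(y)}$ is a unit times a Weierstrass polynomial of degree two in $y_1+y_2$. We normalize this polynomial as $\Delta_\bq=y_1y_2+\O(\e)$, and we let $\gap(\bq)$ be its critical value near $0$.

The \emph{tunnelling amplitude} $W_k(t)$ is the gap of the family in $\VV$ with coordinates $(2\pi ik+y,t)$.
\end{definition}

The function $W_k$ is holomorphic and $\O(\e)$ on a polydisc of radius $\asymp1/\h$ around $t(E)$, with the holes removed. The matrices $(y-y_\pm)(\Lh^\pm)^{-1}$ and $\Delta_\bq\Lh^{-1}$ are holomorphic in $y$. By Proposition \ref{prop:BS} and the maximum principle, they are $\O(e^{1/\h})$. Hence
\begin{equation}\label{eq:almost}
y-y_\pm=\O(\theta),\ \text{ respectively }\ \Delta_\bq(y)=\O(\theta),\quad\text{if $\bq(y)$ is almost singular,}
\end{equation}
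where the sign is the parity of the vector. We also use an elementary fact. Let $U^{\pm1}=\O(1)$, and let $\phi$ be small on a bidisc. Then $U\cdot(y_1y_2+\phi)$ has one critical point near $0$. It lies at distance $\O(\sup|\phi|)$ from $0$, and the critical value is
\begin{equation}\label{eq:crit}
U(0)\phi(0)+\O(\sup|\phi|^2).
\end{equation}

\begin{proposition}[Invariance]\label{prop:inv}
Let $\bq$ be a transversal family for a parameter $\h'$ with $0\leq1/\h'-1/\h\leq1$, with values in $\frac13\QQ$ and with integer vector $k'$. Let $\bn=(k-k',\bn')$ be a bounded shift, and suppose that $t(y)=t(\bq(y))+2\pi i\bn'$ is non-resonant. Let $\omega$ be the supremum of $|W_k|$ on the $\h^2$-neighbourhood of the range of $t(y)$. Then
\[
\gap(\bq)=\pm W_k(t(0))+\O(\e\omega+\theta),
\]
with the minus sign exactly when $\bn$ is odd.
\end{proposition}
\begin{proof}
By \eqref{eq:change} and Proposition \ref{prop:red}, there is a holomorphic family $v(y)\in\VV$ with coordinates $(2\pi ik+\hat y(y),\hat t(y))$, where $\hat y=y+\O(\e)$ and $\hat t=t(y)+\O(\e)$. By Lemma \ref{lem:transfer}, $v(y)$ is almost singular whenever $\det\Lh_{\bq(y)}=0$. The Cauchy estimates give $W_k(\hat t(y))=W_k(t(0))+\O(\e\omega)$ for $y=\O(\e)$.

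\textit{Case} (S). Let $y_\pm(t)$ be the zeros that define $W_k(t)$, and let $y_\pm^\bq$ be those of $\bq$. If $\bn$ is odd, we exchange the labels of the latter. The function $G(y)=\hat y(y)-y_+(\hat t(y))$ equals $y+\O(\e)$. By \eqref{eq:almost},
\[
G(y_+^\bq)=\O(\theta),\qquad G(y_-^\bq)=W_k(\hat t(y_-^\bq))+\O(\theta).
\]
Since $G'=1+\O(\e)$, the result follows by subtraction.

\textit{Case} (A). Let $\Delta(y,t)$ be the Weierstrass polynomial that defines $W_k(t)$. By \eqref{eq:almost}, $\Delta(\hat y,\hat t)$ is $\O(\theta)$ on the zero set of $\Delta_\bq$. We divide it by $\Delta_\bq$. The remainder is affine in $y_1+y_2$. It is $\O(\theta)$ when $|y_1-y_2|$ is a fixed positive constant, since the two roots are then separated. By the maximum principle it is $\O(\theta)$ inside as well. So
\[
\Delta(\hat y,\hat t)=U\Delta_\bq+\O(\theta),\qquad U=1+\O(\e).
\]
By the Morse lemma with parameters, $\Delta(y,t)=\tilde y_1\tilde y_2+W_k(t)$, with $\tilde y=y+\O(\e)$. Thus, in coordinates $\O(\e)$-close to $y$, we have $\Delta_\bq=U^{-1}(y_1y_2+W_k(\hat t)+\O(\theta))$. We apply \eqref{eq:crit}, using $\omega=\O(\e)$.
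\end{proof}

Let us relate the gap to eigenvalues. Consider a non-resonant transversal family obtained by varying $E$ in $P''-E$, or $(E,\mu)$ in $P''+\mu b^w-E$. Here $P''=P+\Op(w)$ with $w=\O(\h)$, and $b$ is as in Theorem \ref{th}. Eigenvalues are those of the truncated operators. We have
\[
y_j=\frac{iT_j}\h(1+\O(\h))(E-\lambda_j(\mu)),
\]
where $\lambda_j'(\mu)$ is the time average of $b$ over $\gamma_j$, modulo $\O(\h)$. In case (S) this gives
\begin{equation}\label{eq:physS}
\gap=\frac{iT_1}\h(1+\O(\h))(E_--E_+).
\end{equation}
In case (A), $\Delta_\bq=U\cdot(E-E_1(\mu))(E-E_2(\mu))$ for some unit $U$. We compare this with $y_1y_2+\O(\e)$. We get $U=-T_1T_2\h^{-2}(1+\O(\h))$, and
\begin{equation}\label{eq:disc}
\mathfrak d(\mu):=(E_2-E_1)^2=(\lambda_2-\lambda_1)^2+\O(\e).
\end{equation}
So $\mathfrak d$ has a single critical point $\mu_c$. The Morse lemma and \eqref{eq:crit} give
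\begin{equation}\label{eq:physA}
\gap=\frac{T_1T_2}{4\h^2}(1+\O(\h))\,\mathfrak d(\mu_c).
\end{equation}
If $P''$ is a real perturbation, then $\mathfrak d$ is real and convex on the real axis. In that case $\mu_c$ is real and is its minimum.

\subsection{A lower bound}
The next lemma shows that our perturbations can couple any two almost degenerate states. Its cost is a power of $R^{1/\h}$, to be compared with $\theta=e^{-cR^2/\h}$.

\begin{lemma}\label{lem:petri}
There is $C_1$, independent of $R$, such that the following holds with $\Xi=R^{C_1/\h}$. Let $u_1,u_2$ be orthonormal eigenfunctions of a real perturbation $P'$, with eigenvalues near $E_0$ such that $|E_1-E_2|\leq\Xi^{-4}$. For every $2\times2$ matrix $\mathsf M$ of norm $1$, there is $w\in\EE_{2R}$, not necessarily even, with
\[
\|w\|_{2R}\leq\Xi,\qquad\langle\Pi\Op(w)\Pi u_j,u_k\rangle=\mathsf M_{kj}.
\]
\end{lemma}
\begin{proof}
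Let $\mathsf K$ be an operator on $\mathrm{span}(u_1,u_2)$, of Hilbert--Schmidt norm $1$. By duality, it suffices to find $w$ with $\|w\|_{2R}\leq R^{C/\h}$ and $|\mathrm{tr}(\mathsf K\Pi\Op(w)\Pi)|\geq\h$.

Let $Z=\bar\lambda z-\lambda\h\partial$. The operator $e^{Z/\h}$ is the unitary translation by $\lambda\in\C$, and the orthogonality relations \cite[Chapter 1]{Fo} give
\[
\frac1{\pi\h}\int_\C|\mathrm{tr}(\mathsf Ke^{Z/\h})|^2\,dL(\lambda)=1.
\]
By Lemma \ref{lem:decay}, $|u_j|e^{-\Phi_0/\h}\leq e^{(C-c|z|^2)/\h}$. So the integrand is at most $e^{(C-c|\lambda|^2)/\h}$. We can therefore fix $|\lambda|\leq C$ such that $|\mathrm{tr}(\mathsf Ke^{Z/\h})|\geq c\h^{1/2}$.

Lemma \ref{lem:decay} also gives $\|Z^lu_j\|\leq e^{C/\h}(C\sqrt{\h l})^l$. Take $l_0=\lceil C/\h\rceil$ with $C$ large. Taylor's formula yields
\[
\Bigl\|e^{Z/\h}u_j-\sum_{l<l_0}\frac{Z^lu_j}{l!\,\h^l}\Bigr\|\leq\frac{\|Z^{l_0}u_j\|}{l_0!\,\h^{l_0}}\leq e^{-1/\h}.
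\]
For $|E-E_0|\leq1$, let $\Op(w_l(E))$ be the remainder of $Z^l$ modulo left multiples of $P'-E$. To pass from $w_l$ to $w_{l+1}$, we form $(\bar\lambda z-\lambda\zeta)w_l-\lambda\h\partial_zw_l$ and eliminate $\zeta^m$. By induction, $w_l$ has degree at most $l$, and $\|w_l\|_{2R}\leq(CR)^l$ for $l\leq l_0$. Hence $w(E)=\sum_{l<l_0}w_l(E)/(l!\,\h^l)$ has norm at most $R^{C/\h}$, and $\Op(w(E_j))u_j=e^{Z/\h}u_j+\O(e^{-1/\h})$.

The matrix of $\Op(w(E))$ has bandwidth $l_0$. Its entries with an index $i\geq n$ are bounded by $R^{C/\h}(\h i)^{C/\h}$. By Lemma \ref{lem:decay}, inserting $\Pi$ changes the products $\langle\Op(w(E))u_j,u_k\rangle$ by $\O(\theta)$. Finally, $\|w(E_2)-w(E_1)\|_{2R}\leq R^{C/\h}\Xi^{-4}$ by the Cauchy estimates in $E$. So $w=w(E_1)$ is suitable when $C_1$ is large.
\end{proof}

\begin{proposition}\label{prop:low}
For $E$ near $E_0$, there is a non-resonant $t=t(E)+\O(1)$ such that $|W_k(t)|\geq R^{-C/\h}$.
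\end{proposition}
\begin{proof}
We take $R$ so large that $\theta$ is negligible compared with all the powers of $R^{-1/\h}$ below. By Proposition \ref{prop:inv}, it suffices to find a non-resonant transversal family, within $\O(\h)$ of $P-E$, whose gap has modulus at least $R^{-C/\h}$.

By Lemma \ref{lem:top}, there is a real perturbation $P'$ for which $\gamma_1,\gamma_2$ are quantized at the energy $E$, while $A_j\in2\pi\h\Z$ for $j\geq3$. In case (A) we fix a polynomial $b$ as in Theorem \ref{th}, and we move $P'$ by $\O(\h^2)$ so that $\mu_c=0$. Let $E_1,E_2$ be the two eigenvalues of $P'$ near $E$. The rest of the spectrum is at distance at least $c\h$. If $|E_1-E_2|\geq\Xi^{-4}$, we conclude by \eqref{eq:physS} or \eqref{eq:physA}.

Otherwise, put $\kappa=\Xi^{-3}$ and $P''=P'+\kappa\Op(w)$, with $w$ given by Lemma \ref{lem:petri}. By \eqref{eq:opnorm}, the terms of second order in perturbation theory are $\O(\kappa^2\Xi^2/\h)=o(\kappa)$.

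In case (S), we take $\mathsf M=\mathrm{diag}(1,0)$ and replace $w$ by its even part. This does not change the diagonal entries. Then $|E_--E_+|\sim\kappa$ for $P''$, and we use \eqref{eq:physS}.

In case (A), let $\mathsf B$ be the Hermitian matrix of $b^w$ on $\mathrm{span}(u_1,u_2)$, with eigenvalues $B_1,B_2$. For $P'$ and $\mu=\h^2$, perturbation theory gives $\mathfrak d^{1/2}=\h^2|B_1-B_2|+\O(\h^3)$. So $|B_1-B_2|\asymp1$ by \eqref{eq:disc}. We take $\mathsf M=\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$ in an eigenbasis of $\mathsf B$. For complex $|\mu|\leq\kappa$, the two eigenvalues of $P''+\mu b^w$ are those of a matrix $E_1+\mu\mathsf B+\kappa\mathsf M+o(\kappa)$. Hence
\[
\mathfrak d(\mu)=(B_1-B_2)^2\mu^2+4\kappa^2+o(\kappa^2).
\]
The critical value of this function is $(4+o(1))\kappa^2$, and we use \eqref{eq:physA}.
\end{proof}

\section{Asymptotics of the amplitude and Conclusion}\label{sec:C}
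\textit{In this section we use only the invariance of $W_k$ and its bounds. From now on $R$ is fixed.}

\subsection{Removing the poles}
For each $(E,\h)$ with $E$ near $E_0$, we choose $k$ such that $|s^0(E)-2\pi ik|$ is minimal. Let
\[
G(t)=\prod_{j\geq3}(1-e^{s_{\gamma_j}})^K,\qquad Kc_0\geq R^2.
\]
This function is invariant under all shifts. Take $r>0$ small, with $2KNr\leq1$. On the polydisc of radius $r/\h$ around $t(E)$ we have $G=\O(e^{1/\h})$. We adjust the radii by $\O(1)$ so that the boundary circles avoid the holes. Let $\Wt$ be the Cauchy integral of $GW_k$ over the product of these circles.

The full Cauchy formula for $GW_k$ has further terms, in which some variable runs around a hole. There $G=\O(e^{(1-Kc_0)/\h})=\O(\theta)$. So, on the polydisc of half the radius, $\Wt$ is holomorphic and $\O(e^{1/\h})$, and
\begin{equation}\label{eq:Wt}
\Wt=GW_k+\O(\theta)\quad\text{at non-resonant points.}
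\end{equation}

Let $\Wt'$ be the function attached to $(E',\h')$, where $0\leq1/\h'-1/\h\leq1$ and $|E'-E|\leq\h$. We apply Proposition \ref{prop:inv} to the families that define the amplitude at $(E',\h')$. At non-resonant points we have $\nabla G=\O(|G|)$. We obtain, at such points and for bounded shifts,
\begin{equation}\label{eq:inv}
\Wt'(t)=\pm\Wt(t+2\pi i\bn')+\O\Bigl(\e\sup_{B(t+2\pi i\bn',\h^2)}|\Wt|+\theta\Bigr).
\end{equation}
Every point is the centre of, or lies well inside, a polydisc of radius at most $1$ whose distinguished boundary is non-resonant. We use this, with the maximum principle, to extend estimates to all points.

\subsection{Laurent expansion}
Let $M=M(E,\h)$ be the supremum of $|\Wt|$ on a large fixed ball around $t(E)$. By Proposition \ref{prop:low} and \eqref{eq:Wt},
\begin{equation}\label{eq:M}
R^{-C/\h}\leq M=\O(\e),\qquad\theta=\O(\h^\infty M).
\end{equation}

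\begin{lemma}[Exponential Type]\label{lem:type}
There is $C_2$, independent of $E$ and $\h$, such that
\[
|\Wt(t(E)+t)|\leq2Me^{C_2|\Re t|}\qquad\text{for }|t|\leq\h^{-1/2}.
\]
\end{lemma}
\begin{proof}
We use \eqref{eq:inv} with $\Wt'=\Wt$ and integer unit shifts. Let $t$ be non-resonant, with $|\Re t|\leq 2\sqrt d$ and $|\Im t|\leq r/4\h$. In $\O(1/\h)$ steps we bring $t(E)+t$ back into the ball that defines $M$. The factors $1+\O(\e)$ accumulate to $1+o(1)$, and the displacements $\h^2$ accumulate to $\O(\h)$. By the maximum principle, $|\Wt(t(E)+iy)|\leq2M$ for all real $y$ with $|y|\leq r/5\h$.

Let $x$ be a real unit vector, and let $|y|\leq\h^{-1/2}$. Consider the subharmonic function $\log(|\Wt(t(E)+iy+\lambda x)|/2M)$ on the half-disc $\Re\lambda\geq0$, $|\lambda|\leq r/8\h$. It is nonpositive on the diameter. By \eqref{eq:M}, it is bounded above by $\O(1/\h)$ on the arc. The harmonic measure of the arc at a real point $\lambda$ is $\O(\h\lambda)$. Hence the function is at most $C_2\lambda$ at that point.
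\end{proof}

By Lemma \ref{lem:type} and \eqref{eq:inv}, the function $\Wt(t(E)+\cdot)/M$ satisfies the hypotheses of Lemma \ref{lem:laurent}. Thus, for $t=t(E)+\O(1)$,
\begin{equation}\label{eq:laurent}
\Wt(t)=\sum_{\nu\in\Z^d,\ |\nu|\leq C_2+1}a_\nu(E,\h)\,e^{\nu\cdot t}+\O(\h^\infty M).
\end{equation}
We identify $\nu$ with a class of $\HH$ by means of our basis. Distinct $\nu$ are then distinct modulo $\HH_0$. Put $\kappa_\nu=\Im S_\nu$. By \eqref{eq:per}, $|e^{\nu\cdot t(E)}|\asymp e^{-\kappa_\nu(E)/\h}$. The exponentials are linearly independent, so
\[
M\asymp\max_\nu|a_\nu|\,e^{-\kappa_\nu(E)/\h}.
\]
Next we use \eqref{eq:inv} with $\bn'=0$. Since the periods $t$ at $(E,\h)$ and at $(E',\h')$ differ by $\O(1)$, we find
\begin{equation}\label{eq:step}
a_\nu(E',\h')-a_\nu(E,\h)=\O(\h^\infty)\,M(E,\h)\,e^{\kappa_\nu(E)/\h}.
\end{equation}
In case (S), we also use \eqref{eq:inv} with an odd shift. It shows that $a_\nu e^{-\kappa_\nu/\h}=\O(\h^\infty M)$ for the classes $\nu$ that are not odd.

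\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{th}]
We divide $I$ into finitely many intervals on which the previous constructions hold. On each of them we have finitely many analytic functions $\kappa_\nu$. Let $F$ consist of the endpoints of these intervals and of the points where two distinct functions $\kappa_\nu$ take the same value. This set is finite.

Let $J\subset I\setminus F$ be a compact interval. By \eqref{eq:M} and \eqref{eq:step}, Lemma \ref{lem:perron} applies with $\tau=1/\h$. It provides a function $\sS$ and a nonempty set $\mathcal B$, with $\kappa_\nu=\sS$ for $\nu\in\mathcal B$, and constants $c_\nu\neq0$. We have $M\asymp e^{-\sS/\h}$, so $\sS>0$ by \eqref{eq:M}. In case (S), all the classes of $\mathcal B$ are odd. By \eqref{eq:Wt} and \eqref{eq:laurent}, at non-resonant points $t=t(E)+\O(1)$,
\[
W_k(t)=G(t)^{-1}\sum_{\nu\in\mathcal B}c_\nu e^{\nu\cdot t}+\O\bigl(\h^\infty e^{-\sS(E)/\h}\bigr).
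\]

Now let $E$, and $\mu_0$ in case (A), be as in the theorem. Varying the energy, and $\mu$ in case (A), defines a transversal family. It is non-resonant on a small polydisc because $|\mathsf D|\geq\delta$. By \eqref{eq:per}, its point $y=0$ lies within $\O(\h^2)$ of $(E,\mu_0)$. At this point,
\[
\nu\cdot t=iS_\nu/\h+\iota_\nu+\O(\h),\qquad G=\mathsf D^K(1+\O(\h)).
\]
Proposition \ref{prop:inv} shows that the gap of this family is $\mathsf D^{-K}\sum c_\nu e^{\iota_\nu}e^{iS_\nu/\h}+\O(\h e^{-\sS/\h})$. We insert this in \eqref{eq:physS} or \eqref{eq:physA}. Passing from the truncated to the true eigenvalues costs only $\O(\theta)$. We obtain \eqref{eq:S} with the constants $c_\nu e^{\iota_\nu}/2i$, and \eqref{eq:A} with the constants $c_\nu e^{\iota_\nu}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $\beta\neq0$, Lemma \ref{lem:top} shows that $S_\beta$ is a nonconstant analytic function of the coefficients of $p$. There are countably many classes. So, for almost every $p$, none of the analytic functions $E\mapsto S_\beta(E)$ vanishes identically. This proves the assertion on injectivity.

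Let $\HH_\R$ be the group of the classes whose action at $E_*$ is real. It contains the ovals and the differences of elements of $\mathcal B$, and $\HH_0$ is a direct summand of it. By injectivity and the Kronecker--Weyl theorem, the character $\chi(\beta)=e^{iS_\beta(E_*)/\h}$ equidistributes in the dual torus of $\HH_\R$ as $1/\h\to\infty$.

For the chosen doublet or crossing, $(E-E_*,\mu_0)/\h$ is a bounded piecewise continuous function of $\chi|_{\HH_0}$, modulo $\O(\h)$. Hence $|\mathsf D|$ and $e^{\sS(E_*)/\h}|\sum c_\beta e^{iS_\beta/\h}|$ are bounded piecewise continuous functions of $\chi$, modulo $\O(\h)$. For fixed $\chi|_{\HH_0}$, they are the moduli of nonzero trigonometric polynomials. They are therefore bounded below outside a set of arbitrarily small measure. We conclude by Theorem \ref{th}.
\end{proof}

\appendix
\section{Almost periodic symbols and difference equations}

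\subsection{Laurent approximation}

\begin{lemma}\label{lem:laurent}
Let $f=f_\h$ be holomorphic on $\{t\in\C^d:|t|\leq3\rho\}$, where $\rho=\log^2\h$, and suppose that $|f|\leq2e^{C_2|\Re t|}$. Suppose also that $f(t+2\pi i\bn)-f(t)=\O(\h^\infty)$ for $|t|\leq2\rho$ and each fixed $\bn\in\Z^d$. Then, on bounded sets,
\[
f=\sum_{|\nu|\leq C_2+1}f_\nu e^{\nu\cdot t}+\O(\h^\infty)
\]
for suitable numbers $f_\nu$.
\end{lemma}
\begin{proof}
Choose $\chi\in C_c^\infty(\R^d)$ with $\sum_\bn\chi(\cdot+2\pi\bn)=1$, and put
\[
f_\nu(x)=(2\pi)^{-d}\int\chi(y)f(x+iy)e^{-\nu\cdot(x+iy)}\,dy.
\]
The numbers $f_\nu(x)e^{\nu\cdot x}$ are the Fourier coefficients of the periodization of $\chi f(x+i\,\cdot)$. This periodization equals $f(x+i\,\cdot)+\O(\h^\infty)$ on bounded sets.

By the Cauchy--Riemann equations, $\partial_{x_j}f_\nu$ is given by the same integral with $i\partial_j\chi$ in place of $\chi$. The translates of $\partial_j\chi$ add up to zero. So the periodization of $(\partial_j\chi)f$ is $\O(\h^\infty)$, with all its derivatives. Hence
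\[
\nabla f_\nu(x)=\O(\h^\infty)\langle\nu\rangle^{-d-1}e^{-\nu\cdot x},\qquad |x|\leq\tfrac32\rho.
\]
For bounded $x$ and $\nu\neq0$, we integrate from $x$ to $x+\rho\nu/|\nu|$, and obtain
\[
f_\nu(x)e^{\nu\cdot x}=\O\bigl(e^{(C_2-|\nu|)\rho}\bigr)+\O(\h^\infty)\langle\nu\rangle^{-d-1}.
\]
The modes $|\nu|>C_2+1$ therefore add up to $\O(\h^\infty)$. For the other modes, $f_\nu(x)=f_\nu(0)+\O(\h^\infty)$.
\end{proof}

\subsection{Convergence of the coefficients}
The last lemma is a version with a parameter of Perron's theorem on Poincar\'e difference equations.

\begin{lemma}\label{lem:perron}
Let $\kappa_\nu$ be finitely many $C^1$ functions on a compact interval $J$. Suppose that any two of them either coincide or never meet. Let $a_\nu(E,\tau)$ be complex numbers, and suppose that $\mathsf m(E,\tau)=\max_\nu|a_\nu|e^{-\tau\kappa_\nu(E)}$ satisfies $\log\mathsf m=\O(\tau)$. Suppose also that
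\[
a_\nu(E',\tau')-a_\nu(E,\tau)=\O(\tau^{-\infty})\,\mathsf m(E,\tau)\,e^{\tau\kappa_\nu(E)}
\]
for $0\leq\tau'-\tau\leq1$ and $|E'-E|\leq1/\tau$. Then there are a function $\sS$ among the $\kappa_\nu$ and constants $c_\nu$, not all zero, with $c_\nu=0$ unless $\kappa_\nu=\sS$, such that uniformly on $J$
\[
(a_\nu-c_\nu)\,e^{-\tau\kappa_\nu}=\O(\tau^{-\infty})\,e^{-\tau\sS}.
\]
\end{lemma}
\begin{proof}
It suffices to treat integer values $\tau=j$. Let $\kappa^{E,j}$ be the function $\kappa_\nu$ for an index $\nu$ that realizes $\mathsf m(E,j)$. From $j$ to $j+1$, the number $|a_\nu|e^{-j\kappa_\nu}$ is multiplied by $e^{-\kappa_\nu}$, up to an error $\O(j^{-\infty})\mathsf m(E,j)$. The distinct functions $\kappa_\nu$ are uniformly separated. So, beyond a threshold independent of $E$, the sequence $\kappa^{E,j}$ is nonincreasing, and
\begin{equation}\label{eq:ratio}
e^{-\kappa^{E,j}(E)}-\O(j^{-\infty})\leq\frac{\mathsf m(E,j+1)}{\mathsf m(E,j)}\leq e^{-\kappa^{E,j+1}(E)}+\O(j^{-\infty}).
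\end{equation}
Thus $\kappa^{E,j}$ is eventually equal to some function $\sS_E$, and $-j^{-1}\log\mathsf m(E,j)\to\sS_E(E)$.

Steps in $E$ give $|\log\mathsf m(E,j)-\log\mathsf m(E',j)|=\O(1+j|E-E'|)$. Hence the convergence is uniform and the limit is continuous. It follows that $\sS_E=\sS$ does not depend on $E$. If $\kappa^{E,j}\neq\sS$, then monotonicity and \eqref{eq:ratio} give $\mathsf m(E,j)=\O(e^{-j(\sS(E)+c)})$. By the uniform convergence, this is impossible for large $j$. So $\kappa^{E,j}=\sS$ beyond a uniform threshold, and \eqref{eq:ratio} gives $\mathsf m\asymp e^{-j\sS}$.

The increments of $a_\nu$ are now $\O(j^{-\infty})e^{j(\kappa_\nu-\sS)}$. If $\kappa_\nu>\sS$, we sum them from the threshold to $j$. If $\kappa_\nu<\sS$, then $a_\nu\to0$, and we sum them from $j$ to infinity. In both cases we get the estimate with $c_\nu=0$. If $\kappa_\nu=\sS$, then $a_\nu=c_\nu(E)+\O(j^{-\infty})$. Any two energies are joined by $\O(j)$ steps, so $c_\nu$ is constant. These constants are not all zero, because $\mathsf m\asymp e^{-j\sS}$.
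\end{proof}

\end{document}
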